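\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hst}{H_{\mathrm{st}}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
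\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Nontrivial quantum cellular automata exist in infinitely many dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum cellular automaton (QCA) is an automorphism of a local operator algebra that enlarges supports by at most a fixed distance.
We prove that, in infinitely many spatial dimensions, some QCA on finite-dimensional sites is not a composition of circuits and shifts, whatever ancillas are added.
This holds for qudits and also for fermions, in at least $X^{1/2-o(1)}$ of the dimensions up to~$X$.
We deduce it from a statement about each odd prime~$p$: in some dimension between $2p-5$ and $2p(p-1)-1$, the group of QCAs modulo circuits has $p$-torsion or is not $p$-divisible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Local interactions carry information at a finite speed.
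In discrete time, the exact form of this property defines a quantum cellular automaton (QCA)~\cite{SW}:
an automorphism of the algebra of local operators under which supports grow by a bounded distance.
Finite depth circuits are QCAs, and so are shifts.
The classification problem asks what else there is.
Its answer in spatial dimension~$d$ is an abelian group~$Q_d$, consisting of QCAs modulo those that become circuits once ancillas are added.
There is one such group for qudits and another for fermions.

The group $Q_1$ is given by an index~\cite{GNVW,FPPV}.
In two dimensions every QCA is stably a circuit composed with a shift.
This was proved for qudits by Freedman and Hastings~\cite{FH} and for fermions by Kwan, Long, and Haah~\cite{KLH}.
The latter authors also show that shifts in dimension $d\ge2$ become circuits if the ancillas need not be uniformly bounded.
We allow such ancillas, so that $Q_2=0$ in both settings.
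The first candidate for a nonzero class in~$Q_3$ was found by Haah, Fidkowski, and Hastings~\cite{HFH}.
Its nontriviality was proved only recently~\cite{KLH2}, as was that of a family of Clifford QCAs on odd prime qudits~\cite{Yang}.

Beyond three dimensions there are many candidates.
They come from Witt groups of finite abelian groups~\cite{Haah,Sun} and from Stiefel--Whitney classes~\cite{ChenHsin,FHHspt,Sun}.
It is also known that the $Q_d$ are the homotopy groups of a spectrum~\cite{CGT,JY,Ludewig}.
These works do not prove any of the candidates nontrivial against arbitrary circuits, and they leave open whether $Q_d$ vanishes for all large~$d$.
There are two difficulties.
The expected invariants are characteristic numbers of curved manifolds, but a hypothetical circuit on a flat lattice comes with no rule for placing it on such a manifold.
Also, the proofs in three dimensions rest on the classification in one and two dimensions, and no classification is known beyond that.

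In this paper, we prove that $Q_d\neq0$ for infinitely many~$d$, both for qudits and for fermions.
More precisely, for every odd prime~$p$ there is a dimension~$j$ with
\[
 2p-5\le j\le 2p(p-1)-1,\qquad j\equiv-1,\,-2,\text{ or }-3 \pmod{2p-2},
\]
such that multiplication by~$p$ on~$Q_j$ is not bijective (\ref{cor:prime}).
It follows that at least $X^{1/2-o(1)}$ of the dimensions up to~$X$ carry a nontrivial QCA (\ref{cor:density}).
Moreover, each odd prime is seen in infinitely many dimensions (\ref{cor:every}).
The Witt groups and characteristic classes behind the candidates above are $2$-primary, so they cannot account for the whole classification.
Our result is an existence theorem: it does not say which admissible~$j$ occurs, and it does not single out a QCA in that dimension.

The proof treats all lower dimensions at once, without classifying any of them.
Its subject is a higher-form symmetry~$V$ with group $\ZZ/p^e$, whose operators live on $d$-dimensional cycles in a lattice of much higher dimension.
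We try to make $V$ on-site, one face of a cubulation at a time.
The obstruction met on $j$-dimensional faces is a cohomology class of an Eilenberg--MacLane space with coefficients in~$Q_j$.
A last obstruction has coefficients in~$U(1)$, and in the stable range it is always killed by~$p$.
So if $Q_1,\dots,Q_d$ all vanished, then $V^p$ would be unobstructed.
We construct a symmetry for which this is false.
The test takes place on a cyclic cover of a thickened lens space, with deck transformation~$g$.
For an unobstructed symmetry, a certain symmetry operator times $g^{-1}$ is conjugate to~$g^{-1}$.
For ours, the traces of these two operators differ by a primitive $p^e$-th root of unity.

Several ingredients have precedents.
Obstructions to on-site symmetry with coefficients in QCA groups were introduced in~\cite{TLE,SZJL}, developed in~\cite{CGT,JY2}, and proposed for higher-form symmetries in~\cite{FCHK}.
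Our flux operators form an anomalous boundary symmetry in the manner of Else and Nayak~\cite{EN}; for $p=3$ their anomaly is the Pontryagin statistics of~\cite{Pont}.
Phases that depend on such a flux are the mechanism behind the models of~\cite{ChenHsin,FHHspt,Sun}.
Permutations of copies were used to build invariants in~\cite{Sopenko,JST,Yang}, and the phase of a twisted trace is familiar from momentum polarization~\cite{TZQ}.
What we add is the trace formula on covers and its comparison with the exponent of stable cohomology.

The sections are arranged as follows.
We first attach a class in~$Q_j$ to each face of a QCA supported near a $j$-skeleton, with bounds independent of the size of the faces (\ref{prop:faces}).
We then relate locally defined cochains to the cohomology of Eilenberg--MacLane spaces (\ref{prop:local}).
Together these give the splitting theorem for higher-form symmetries (\ref{thm:split}).
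Next we construct our symmetry and compute its twisted trace (\ref{prop:trace}).
The last section proves the main theorem (\ref{thm:main}) and its corollaries.

\subsection{Conventions}

A \emph{system} on $\RR^n$ is a locally finite family of sites, several of which may share a position.
In the \emph{bosonic} setting each site carries a matrix algebra.
In the \emph{fermionic} setting it carries a finite-dimensional central simple $\ZZ/2$-graded $*$-algebra as in~\cite{KLH}, and all tensor products and homomorphisms are graded.
The algebra of the system is the algebraic tensor product over the sites.
Local dimensions are finite but need not be bounded.
We treat the two settings together.

For a homogeneous unitary~$u$ we put $\Ad u(x)=(-1)^{|u||x|}uxu^\dagger$.
Then $\Ad$ is multiplicative, its kernel consists of scalars, and $\Ad u$ is the identity away from the support of~$u$.
After adding a Majorana mode where necessary, every site is the endomorphism algebra of a graded Hilbert space.
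Every automorphism of finitely many sites is then of the form $\Ad u$.

Distances are $\ell_\infty$ distances, and $S^{+\ell}$ and $S^{-\ell}$ are the $\ell$-neighborhood and the $\ell$-interior of~$S$.
For $\ell\ge1$, the symbol $O(\ell)$ is a length bounded by~$\ell$ times a constant that depends only on the ambient dimension.
We write $L\gg\ell$ if $L/\ell$ exceeds a sufficiently large constant of this kind.
Simplicial cochains are normalized.

\section{QCAs on skeleta}

\subsection{Circuits}

\begin{definition}
A \emph{QCA} of \emph{spread}~$\ell$ is a $*$-automorphism~$\alpha$ of the algebra of a system such that $\Supp\alpha(x)\subseteq(\Supp x)^{+\ell}$ for all~$x$.
A \emph{gate} is an automorphism of finitely many sites, extended by the identity.
A \emph{circuit} is a finite sequence of layers, each a family of gates with disjoint supports of bounded diameter.
Consider sequences of gates from successively later layers in which consecutive gates overlap.
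The \emph{range} of the circuit is the supremum of the diameter of the total support of such a sequence.
\end{definition}

We will control the range of our circuits, but not their depth.
Range is subadditive under composition and does not increase when gates are deleted.
The action of a circuit of range~$\rho$ on operators supported in~$S$ is determined by its gates in~$S^{+\rho}$.
If the sites are moved by a proper $\lambda$-Lipschitz map, then spreads and ranges are multiplied by at most~$\lambda$.

We do not distinguish $\alpha$ from $\alpha\otimes\id$.
Thus we may add ancillas, and we may discard sites on which $\alpha$ is the identity.
Two QCAs \emph{agree on}~$S$ if they act in the same way on operators supported in~$S$.
The following lemma is standard~\cite{ANW,KLH}.

\begin{lemma}\label{lem:pair}
Let $\alpha$ have spread~$\ell$, and let $\alpha'$ be a copy of~$\alpha$ in which each site is displaced by at most~$\ell$.
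For a set~$T$ of sites, let $\mathsf S_T$ swap each site of~$T$ with its copy.
Then
\[
 \mathsf P_T=(\alpha\otimes\id)\,\mathsf S_T\,(\alpha^{-1}\otimes\id)\,\mathsf S_T
\]
is a circuit of range $O(\ell)$.
It agrees with $\alpha\otimes\alpha'^{-1}$ farther than $O(\ell)$ from the sites outside~$T$.
It is the identity farther than $O(\ell)$ from~$T$, and also wherever $\alpha$ is the identity on an $O(\ell)$-neighborhood.
\end{lemma}

\begin{proof}
The swaps commute with each other, and so do their conjugates by $\alpha\otimes\id$.
All have diameter $O(\ell)$.
Grouping them by a colored tiling turns each family into $O(1)$ layers.
The other claims are read off from the formula.
\end{proof}

\begin{definition}
A QCA is \emph{trivial} if it is a circuit after adding ancillas.
We write $Q_n$ for the set of QCAs on~$\RR^n$, where $\alpha$ and~$\beta$ are identified if $\alpha\otimes\beta^{-1}$ is trivial.
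\end{definition}

By~\ref{lem:pair}, $Q_n$ is an abelian group with $[\alpha\otimes\beta]=[\alpha\beta]=[\alpha]+[\beta]$, and a bounded displacement of the sites does not change the class.
In particular we may round positions to~$\ZZ^n$.
By~\cite[\S6]{KLH}, for $n\ge2$ every shift is trivial and every class has a periodic representative.
A nonzero class therefore gives a periodic QCA that is not stably a composition of circuits and shifts.

\subsection{Unrolling and squeezing}

The constructions of this subsection are variants of the pleating of~\cite{FHH} and~\cite[\S6]{KLH}.
We give proofs because we need bounds in terms of the spread alone.

\begin{lemma}\label{lem:slab}
A QCA of spread~$\ell$ that is the identity on a slab $\{|x_1|\le2\ell\}$ is trivial.
\end{lemma}

\begin{proof}
It is the tensor product of two QCAs supported on opposite half-spaces.
Let $\alpha_0$ be the one on $x_1>0$, and let $\alpha_i$ be its translate by~$i$ along the first axis.
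Then
\[
 \alpha_0\otimes\bigotimes_{i\ge1}(\alpha_i^{-1}\otimes\alpha_i)=\bigotimes_{i\ge0}(\alpha_i\otimes\alpha_{i+1}^{-1}).
\]
Both infinite products are locally finite, and both are circuits by~\ref{lem:pair}.
The other half-space is treated in the same way.
\end{proof}

\begin{lemma}[Unrolling]\label{lem:unroll}
Let $\alpha$ be a QCA on~$\RR^n$ of spread~$\ell$, and let $I$ be an interval of length $\gg\ell$.
There is a QCA~$\alpha'$ of spread $O(\ell)$ that agrees with~$\alpha$ on $I^{-O(\ell)}\times\RR^{n-1}$.
If $\alpha$ is the identity on $I^{+O(\ell)}\times S$, then $\alpha'$ is the identity on $\RR\times S^{-O(\ell)}$.
\end{lemma}

\begin{proof}
Write $I=[a,b]$.
For each $i\in\ZZ$ take a copy of the system, carrying $\alpha^{(-1)^i}$.
Compose the tensor product with the inverses of the circuits $\mathsf P_T$ of~\ref{lem:pair} for the pairs of copies $(i,i+1)$.
Here $T=\{x_1\ge b\}$ for even~$i$ and $T=\{x_1\le a\}$ for odd~$i$.
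The result is the identity at the sites with $x_1\notin I^{+O(\ell)}$, which we discard.
It couples copy~$i$ to copy $i+1$ only near $x_1=b$ for even~$i$, and only near $x_1=a$ for odd~$i$.
Now move copy~$i$ by the isometry of the first axis that sends $I$ to $I+i(b-a)$, reversing orientation when $i$ is odd.
The coupled ends become adjacent, and we obtain~$\alpha'$.
The last claim follows from the last claim of~\ref{lem:pair}.
\end{proof}

The first assertion below is the local computability theorem of~\cite[\S6]{KLH}.

\begin{proposition}\label{prop:ball}
Two QCAs of spread~$\ell$ that agree on a ball of radius $\gg\ell$ have the same class.
A signed permutation of the coordinates acts on~$Q_n$ by its determinant.
\end{proposition}

\begin{proof}
The quotient~$\gamma$ of the two QCAs is the identity on a large box.
Unroll it along the first axis, using an interval well inside the box.
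The result agrees with~$\gamma$ on a slab, so it has the same class by~\ref{lem:slab}.
It is the identity on $\RR$ times a slightly smaller box.
After repeating this for every axis we reach the identity.

Let $\tau$ be the reflection in a hyperplane $x_i=0$ or $x_i=x_k$.
Fold a QCA~$\alpha$ by moving the sites on one side of the hyperplane to their mirror images.
The folded QCA is trivial, since one side is empty.
On a large ball on the other side it agrees with $\alpha\otimes\tau(\alpha)$.
Hence $[\tau(\alpha)]=-[\alpha]$, and such reflections generate the signed permutations.
\end{proof}

\begin{lemma}[Squeezing]\label{lem:squeeze}
Every class in~$Q_n$ has a representative of spread~$1$.
If $\alpha$ is trivial and has spread~$\ell$, then on any bounded set it agrees with a circuit of range $O(\ell)$.
\end{lemma}

\begin{proof}
Let $\alpha$ have spread~$\ell$ and let $0<\epsilon\le1$.
Let $\rho_i$ replace each coordinate~$s$ by $\operatorname{sign}(s)\max(|s|-i,0)$, and put $\phi_i(x)=\epsilon x+(1-\epsilon)\rho_i(x)$.
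These maps are $1$-Lipschitz homeomorphisms, $\phi_0$ is the identity, and $|\phi_{i+1}(x)-\phi_i(x)|\le1$.
Let $\alpha_i$ be $\alpha$ with its sites moved by~$\phi_i$.
The identity
\[
 \alpha\otimes\alpha_k^{-1}\otimes\bigotimes_{0<i<k}(\alpha_i^{-1}\otimes\alpha_i)=\bigotimes_{0\le i<k}(\alpha_i\otimes\alpha_{i+1}^{-1})
\]
and~\ref{lem:pair} show that $\alpha\otimes\alpha_k^{-1}$ is, with ancillas, a circuit of range $O(\ell)$, uniformly in $k$ and~$\epsilon$.

Let $\alpha^{(\epsilon)}$ be $\alpha$ with its sites moved by $x\mapsto\epsilon x$.
It agrees with~$\alpha_k$ on the ball of radius $\epsilon k-O(\ell)$ about the origin.
For large~$k$, \ref{prop:ball} gives $[\alpha^{(\epsilon)}]=[\alpha_k]=[\alpha]$, which proves the first claim.
If $\alpha$ is trivial, include its ancillas from the start and choose $\epsilon$ so small that $\alpha^{(\epsilon)}$ is a circuit of range at most~$\ell$.
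Then $\alpha=(\alpha\otimes\alpha_k^{-1})\circ\alpha_k$ agrees with a circuit of range $O(\ell)$ on a ball as large as we please.
\end{proof}

\subsection{Classes on faces}

Consider the cubulation of~$\RR^N$ with vertex set $L\ZZ^N$, where $L\gg\ell$ is an integer.
Each face is oriented by listing its coordinates in increasing order.

\begin{definition}
A QCA~$\Phi$ on~$\RR^N$ is \emph{$j$-skeletal} with parameter~$\ell$ if it has spread~$\ell$ and is the identity at all sites farther than~$\ell$ from the $j$-skeleton.
\end{definition}

Let $\Phi$ be $j$-skeletal with $1\le j<N$, and let $F$ be a $j$-face.
Unroll $\Phi$ successively in the directions of~$F$, using intervals that stop a suitable distance $O(\ell)$ short of the ends of~$F$.
The result is the identity at distances between $O(\ell)$ and $L/2$ from the plane of~$F$, so it restricts to the sites within $O(\ell)$ of that plane.
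Projecting to the plane, we obtain a QCA~$\Phi_F$ on~$\RR^j$ of spread $O(\ell)$.
It agrees with the projection of~$\Phi$ on~$F$, except within $O(\ell)$ of~$\partial F$.
We put
\[
 [\Phi]_F=[\Phi_F]\in Q_j,\qquad [\Phi]=\sum_F[\Phi]_F\,F .
\]

\begin{proposition}\label{prop:faces}
Let $\Phi$ and $\Psi$ be $j$-skeletal with parameter~$\ell$.
\begin{enumerate}
\item $[\Phi]_F$ depends only on the action of~$\Phi$ near~$F$, and $[\Phi\Psi]=[\Phi]+[\Psi]$.
\item The chain $[\Phi]$ is a cycle.
\item If $[\Phi]_F=0$, there is a circuit of range $O(\ell)$, supported within $O(\ell)$ of~$F$, that agrees with~$\Phi$ near~$F$ except within $O(\ell)$ of~$\partial F$.
\item For every $(j+1)$-face~$E$ and every $\xi\in Q_j$, there is a circuit of range $O(1)$, on ancillas within $O(1)$ of~$E$, that is $j$-skeletal with parameter $O(1)$ and has class $\xi\,\partial E$.
\end{enumerate}
None of these bounds depends on~$L$.
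\end{proposition}

We call the circuit in (4) a \emph{pump}.

\begin{proof}
(1) follows from~\ref{prop:ball}.
For (3), apply~\ref{lem:squeeze} to~$\Phi_F$, keep the gates that lie over~$F$ and away from~$\partial F$, and place their ancillas on~$F$.

(2) Let $F'$ be a $(j-1)$-face, and translate it so that its plane contains the origin.
Split the coordinates as $x=(x^\parallel,x^\perp)$ accordingly.
Move all sites by the proper map $x\mapsto(x^\parallel,|x^\perp|)\in\RR^j$.
The image lies in a half-space, so the resulting QCA is trivial by~\ref{prop:ball}.
Consider the ball of radius $L/4$ about the point whose first $j-1$ coordinates are the center of~$F'$ and whose last coordinate is~$L/2$.
Its preimage meets the $j$-skeleton only in the $j$-faces that contain~$F'$.
So the classes of these faces, each computed in the coordinates $(x^\parallel,|x^\perp|)$, sum to zero.
By the sign rule of~\ref{prop:ball}, this says that $F'$ has coefficient zero in~$\partial[\Phi]$.

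(4) Write $E=E'\times[0,L]$, and choose a representative~$\beta$ of~$\xi$ of spread~$1$.
Place a copy~$\beta_i$ at each height $i=0,\dots,L$.
For each $i<L$ take the circuit $\mathsf P_T$ for $\beta_{i+1}\otimes\beta_i^{-1}$, with $T$ the set of sites over~$E'$.
Apply those with even~$i$ and then those with odd~$i$.
Over the interior of~$E'$ the product is the identity at heights $0<i<L$, and is $\beta$ at height~$L$.
So it is supported within $O(1)$ of~$\partial E$.
By (2), its class is a cycle on~$\partial E$ with coefficient~$\xi$ on the top face.
It is therefore $\pm\xi\,\partial E$, and we replace $\xi$ by~$-\xi$ if necessary.
\end{proof}

\section{Cohomology of local rules}

From now on $p$ is a prime, $q=p^e$, and $A=\ZZ/q$.

\subsection{Stable cohomology}

Let $G$ be an abelian group.
The group $H^{r+t}(K(A,r);G)$ is independent of $r\ge t+2$, and we denote it by $\Hst^t(A;G)$.
Multiplication by an integer~$n$ on~$A$ induces multiplication by~$n$ on this group.

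\begin{lemma}\label{lem:cartan}
We have $\Hst^0(A;G)=\{x\in G\mid qx=0\}$ and $\Hst^1(A;G)=G/qG$.
For $t\ge2$, the group $\Hst^t(A;G)$ is killed by~$p$.
All these groups vanish if multiplication by~$p$ on~$G$ is bijective.
If $p$ is odd and $t<2p^2-2$, then $\Hst^t(A;G)=0$ unless $t\equiv0,1,2\pmod{2p-2}$.
\end{lemma}

\begin{proof}
We use the following results of Cartan~\cite{Cartan}.
The stable integral homology groups of $K(A,r)$ are $H_0=A$, $H_1=0$, and finite $\FF_p$-vector spaces~$H_t$ for $t\ge2$.
For odd~$p$, the stable homology with coefficients in~$\FF_p$ is, as a graded vector space, a polynomial algebra on generators of degrees $2p^i-2$ ($i\ge1$) tensored with an exterior algebra on generators of degrees $2p^i-1$ ($i\ge0$).

All claims but the last follow from $\Hst^t(A;G)\cong\Hom(H_t,G)\oplus\Ext(H_{t-1},G)$.
If this group is nonzero, then so is the stable $\FF_p$-homology in degree~$t$.
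Below degree $2p^2-2$ the only generators have degrees $1$, $2p-2$, and $2p-1$.
\end{proof}

\subsection{Local rules}

Let $Y$ be a cubulation of~$\RR^N$, and let $r$ satisfy $N/2+2\le r\le N$.
Fix an integer $R\ge1$.
For a cell~$\sigma$ of~$Y$, let $\sigma^+$ be the closed box obtained by extending~$\sigma$ by $R$ cells in every direction.
The letters $w$ and~$y$ denote finitely supported $A$-valued cochains on~$Y$ of degrees $r-1$ and $r-2$.

\begin{definition}
A \emph{local rule} of degree~$i$ is a map $w\mapsto o(w)\in C^i(Y;G)$ such that $o(0)=0$ and $o(w)(\sigma)$ depends only on $w|_{\sigma^+}$.
It is \emph{gauge invariant} if $o(w)(\sigma)$ depends only on $\delta w|_{\sigma^+}$.
A \emph{local functional} of one or several finitely supported cochains is a sum, over the cells~$\sigma$, of $G$-valued functions of their restrictions to~$\sigma^+$, each of which vanishes at zero.
\end{definition}

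No linearity or translation invariance is assumed.

\begin{proposition}\label{prop:local}
\leavevmode
\begin{enumerate}
\item Let $o$ be a local rule of degree~$i$, where $r-1\le i<N$, such that $\delta o$ is gauge invariant.
If $n$ kills $\Hst^{i+1-r}(A;G)$, then
\[
 o(nw)=\kappa(w)+\delta\lambda(w)
\]
for a gauge invariant local rule~$\kappa$ and a local rule~$\lambda$.
\item Let $\theta(w,y)$ be a local functional that depends on~$y$ only through~$\delta y$ and obeys $\theta(w,y+y')=\theta(w,y)+\theta(w+\delta y,y')$.
Then there is a local functional~$\kappa$ with
\[
 \theta(pw,py)=\kappa(w+\delta y)-\kappa(w).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(Three spaces)
For a chain complex~$C$, let $\Gamma(C)$ be its Dold--Kan simplicial group.
Its group of $b$-simplices is the sum of one copy of~$C_i$ for each surjection $[b]\to[i]$.
For each cell~$\sigma$ define, with coefficients in~$A$ and with the leftmost term in degree zero,
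\begin{align*}
 \calF(\sigma)&=\Gamma\big(C^{r-1}(\sigma^+)\leftarrow C^{r-2}(\sigma^+)\leftarrow\cdots\leftarrow C^0(\sigma^+)\big),\\
 \calZ(\sigma)&=\Gamma\big(Z^r(\sigma^+)\big),\\
 \calK(\sigma)&=\Gamma\big(Z^r(\sigma^+)\leftarrow C^{r-1}(\sigma^+)\leftarrow\cdots\leftarrow C^0(\sigma^+)\big).
\end{align*}
The third complex is the mapping cone of the map~$\delta$ from the first to the second.
So $\calF(\sigma)\to\calZ(\sigma)\to\calK(\sigma)$ is a homotopy fiber sequence, compatible with restriction to the faces of~$\sigma$.

Glue the products $\sigma\times|\calF(\sigma)|$ along these restrictions to form the homotopy colimit~$|\calF|$, and define $|\calZ|$ and~$|\calK|$ likewise.
Boxes are contractible, so every $\calK(\sigma)$ is a $K(A,r)$ and the restrictions between them are equivalences.
Since $\RR^N$ is contractible, $|\calK|\simeq K(A,r)$.
By Puppe's theorem~\cite{Puppe}, the homotopy colimit of fiber sequences over such a diagram of bases is again a fiber sequence:
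\begin{equation}\label{eq:fibration}
 |\calF|\longrightarrow|\calZ|\longrightarrow|\calK|\simeq K(A,r).
\end{equation}
Multiplication by an integer on~$A$ acts on the whole sequence.
The space $|\calZ|$ is a cell complex of dimension~$N$.
Its cellular cochains that vanish at the zero cocycle are exactly the gauge invariant local rules.

(The fiber)
The cohomology of~$|\calF|$ is computed by the double complex of functions $\prod_\sigma\mathrm{Fun}(\calF(\sigma)_b,G)$.
Call the differential in~$\sigma$ horizontal.
The constant functions split off and contribute $G$ in degree zero.
For fixed~$b$, an element of $\calF(\sigma)_b$ is an assignment of values to independent variables, each located at a cell of~$\sigma^+$.
By inclusion--exclusion, a function of these variables is uniquely a sum of components indexed by sets~$T$ of variables.
The $T$-component depends only on the variables in~$T$, and vanishes when any one of them is zero.
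(This device also underlies the lattice Poincar\'e lemma of~\cite{KS}.)

The horizontal differential preserves~$T$.
A nonempty~$T$ occurs at those cells~$\sigma$ for which $\sigma^+$ contains the locations of its variables.
The interiors of these cells, if there are any, form a bounded open box in~$\RR^N$.
So the $T$-part of the horizontal complex computes the compactly supported cohomology of an open box.
It is exact except in degree~$N$, where its cohomology is given by summing over the cells.

Let $\calL^b$ be the group of local functionals of a finitely supported $b$-simplex on~$Y$.
We have shown that the nonconstant part of the horizontal complex is exact below degree~$N$ and has cohomology~$\calL^b$ in degree~$N$.
Therefore
\begin{equation}\label{eq:fiber}
 \widetilde H^i(|\calF|;G)=0\quad(i<N),\qquad H^{N+b}(|\calF|;G)=H^b(\calL^\bullet)\quad(b\ge0).
\end{equation}
Since this holds for all~$G$, the fibration~\eqref{eq:fibration} has a Serre exact sequence
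\begin{equation}\label{eq:serre}
 H^i(|\calK|)\to H^i(|\calZ|)\to H^i(|\calF|)\to H^{i+1}(|\calK|)
\end{equation}
for $0<i\le N+r-2$.
This range includes $i=N+1$.

(Proof of (1))
The rule $c=\delta o$ is a cocycle of degree $i+1\le N$ on~$|\calZ|$.
Its class pulls back to zero on~$|\calF|$.
If $i+1<N$, this follows from~\eqref{eq:fiber}.
If $i+1=N$, the pullback is the functional $\sum_\sigma\delta o(w)(\sigma)$, which vanishes because $o(w)$ is finitely supported.
By~\eqref{eq:serre}, the class of~$c$ comes from $H^{i+1}(K(A,r);G)$.
Hence $c(nw)=\delta\kappa(w)$ for a cochain~$\kappa$ on~$|\calZ|$.
Subtracting the cocycle $\kappa(0)$, we may assume that $\kappa(0)=0$.
Now $o(nw)-\kappa(w)$ is a closed local rule of degree less than~$N$.
Horizontal exactness for $b=0$ gives~$\lambda$.

(Proof of (2))
A $1$-simplex of~$\calF$ is a pair $(w,y)$ with endpoints $w$ and $w+\delta y$.
The hypotheses say that $\theta$ depends only on the endpoints and is additive under concatenation.
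So $\theta$ is a cocycle in~$\calL^1$ and defines a class in $H^{N+1}(|\calF|)$.
Since $H^{N+1}(|\calZ|)=0$, this group injects into $H^{N+2}(K(A,r);G)=\Hst^{N+2-r}(A;G)$.
By~\ref{lem:cartan}, multiplication by~$p$ on~$A$ acts on it by zero.
Thus $\theta(pw,py)$ is the coboundary of some $\kappa\in\calL^0$.
\end{proof}

\section{Higher-form symmetries}

Let $\calT$ be the Freudenthal triangulation of~$\RR^N$ with vertex set~$\ZZ^N$.
The vertices of each simplex are ordered by the coordinatewise order.
It subdivides the cubulation of side~$L$, whose chains we call \emph{coarse}.
In this section chains are finitely supported and have coefficients in~$A$, unless other coefficients are indicated.
We fix $d\ge1$ and $N\ge2d+2$.

\begin{definition}
A \emph{$d$-dimensional symmetry} is a family of commuting even unitaries~$V_\sigma$, indexed by the $(d+1)$-simplices of~$\calT$, with the following properties.
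Each $V_\sigma$ is supported within a fixed distance of~$\sigma$ and has $V_\sigma^q=1$.
The products $V(y)=\prod_\sigma V_\sigma^{y(\sigma)}$ satisfy $V(\partial\eta)=1$ for every $(d+2)$-chain~$\eta$.
\end{definition}

The unitary $V(y)$ depends only on the cycle $W=\partial y$, and we also write it as~$V[W]$.
The automorphism $\Ad V[W]$ has bounded spread, uniformly in~$W$.
It is the identity beyond a bounded distance from~$W$.
Indeed, $y$ can be chosen to avoid any box that $W$ avoids, because the complement of a box has no homology in degree~$d$.

\begin{definition}
A \emph{circuit rule} assigns to each coarse $d$-chain~$w$ a product
\[
 C(w)=\prod_{i=1}^{s}\ \prod_{F\in\mathcal R_i}u_{i,F}(w).
\]
Here each \emph{round}~$\mathcal R_i$ is a set of pairwise disjoint faces, and $u_{i,F}(w)$ is a homogeneous unitary supported within $L/3$ of~$F$.
This unitary depends only on the restriction of~$w$ to a neighborhood of~$F$ of fixed size, and equals~$1$ when that restriction vanishes.
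A symmetry~$V$ \emph{splits} if, for some~$L$ and some ancillas, there is a circuit rule with
\begin{equation}\label{eq:split}
 C(w+\partial y)=V(y)\,C(w)
\end{equation}
for all coarse $w$ and~$y$.
In the fermionic setting these unitaries and equations are understood up to sign.
\end{definition}

The sign convention makes the order within a round irrelevant.
Any family of unitaries attached to all the faces can be arranged in $O(1)$ rounds, according to the position of the face modulo~$2L$.
An on-site symmetry splits, with $C(w)$ the product of its on-site operators over~$w$.

\begin{theorem}\label{thm:split}
Let $V$ be a $d$-dimensional symmetry.
For $1\le j\le d$, let $n_j$ be a positive integer that kills $\Hst^{d-j}(A;Q_j)$.
Then $V^n$ splits for $n=p\,n_1\cdots n_d$.
\end{theorem}

\begin{proof}
Identify coarse $i$-chains with $(N-i)$-cochains on the dual cubulation~$Y$, so that $\partial$ becomes~$\delta$.
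Put $r=N-d+1$.
Then $w$ and~$y$ have the degrees used in~\ref{prop:local}, and $N/2+2\le r\le N$.
For a circuit rule~$C$ and chains with $\delta w=\delta w'$, put
\[
 \Phi(w,w')=\Ad\big(C(w)^{-1}\,V[w-w']\,C(w')\big).
\]
These automorphisms obey $\Phi(w,w')\Phi(w',w'')=\Phi(w,w'')$.

We proceed by descending induction on~$j$.
The hypothesis is that all $\Phi(w,w')$ are $j$-skeletal with parameter~$\ell_j$, and that all $C(w)$ are circuits of range at most~$\ell_j$, where $\ell_j$ does not depend on~$L$.
For $j=d$ this holds with $C=1$.
For $j\ge1$, we will replace $V$ by~$V^{n_j}$ and modify~$C$ so that the hypothesis holds for $j-1$ with $\ell_{j-1}=O(\ell_j)$.
It therefore suffices to fix $L\gg\ell_0$ at the outset.
Each step adds finitely many ancillas per face, because there are finitely many restrictions of~$w$ to a bounded set.

(Local reference chains)
For a face~$F$ with dual cell~$\sigma$, put $U_F=\sigma^+$.
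We take $R$ so large that the action of $\Phi(w,w')$ near~$F$ is determined by the restrictions of $w$ and~$w'$ to~$U_F$.
We enlarge $R$ whenever $C$ changes.
For each $r$-cocycle~$z$ on~$U_F$ choose a primitive $s_F(z)$ on~$U_F$, with $s_F(0)=0$.
Given~$w$, the difference $s_F(\delta w)-w$ is a cocycle on the box~$U_F$, and hence a coboundary there.
Extending its primitive by zero, we find a chain~$w^F$ with $\delta w^F=\delta w$ everywhere and $w^F=s_F(\delta w)$ on~$U_F$.

The action of $\Phi(w,w^F)$ near~$F$ depends only on $w|_{U_F}$, and is trivial if this restriction vanishes.
If $\delta w=\delta w'$, the same $w^F$ serves for~$w'$, and
\begin{equation}\label{eq:reference}
 \Phi(w,w')=\Phi(w,w^F)\,\Phi(w',w^F)^{-1}.
\end{equation}

(Removing the classes on faces)
Define $o(w)=\sum_F[\Phi(w,w^F)]_F\,F$, summed over the $j$-faces.
This is a local rule of degree $N-j$ with coefficients in~$Q_j$.
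By~\eqref{eq:reference} and \ref{prop:faces}(1),
\[
 [\Phi(w,w')]=o(w)-o(w').
\]
We claim that $\delta o$ is gauge invariant.
If $\delta w=\delta w'$ on a box~$\sigma^+$, then as above we can change $w'$ outside the box so that $\delta w=\delta w'$ everywhere.
Then $o(w)-o(w')$ is a cycle by \ref{prop:faces}(2), so $\delta o(w)(\sigma)=\delta o(w')(\sigma)$.

Since $(N-j)+1-r=d-j$, \ref{prop:local}(1) gives $o(n_jw)=\kappa(w)+\delta\lambda(w)$ with $\kappa$ gauge invariant.
Here $\lambda(w)$ is a $(j+1)$-chain with coefficients in~$Q_j$.
Let $P(w)$ be the product of the pumps of \ref{prop:faces}(4) for its coefficients, using the empty circuit for a zero coefficient.
Replace $V$ by~$V^{n_j}$ and $C(w)$ by $C(n_jw)P(w)$.
The new automorphisms are still $j$-skeletal, with parameter $O(\ell_j)$, and their classes are
\[
 -\delta\lambda(w)+o(n_jw)-o(n_jw')+\delta\lambda(w')=\kappa(w)-\kappa(w')=0 .
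\]

(Clearing the faces)
By \ref{prop:faces}(3), for each $j$-face~$F$ we can now choose a circuit $\Gamma_F(w)$ of range $O(\ell_j)$ that agrees with $\Phi(w,w^F)$ near~$F$, away from~$\partial F$.
We choose it to depend only on $w|_{U_F}$, and to be empty when this restriction vanishes.
Multiply $C(w)$ on the right by $\prod_F\Gamma_F(w)$.
By~\eqref{eq:reference}, the new $\Phi(w,w')$ is the identity on each face except within $O(\ell_j)$ of its boundary.
So it is $(j-1)$-skeletal, which completes the induction step.

(Vertices)
When $j=0$, each $\Phi(w,w')$ is a product of gates, one near each vertex.
For a vertex~$F$ let $\Gamma_F(w)$ be the gate of $\Phi(w,w^F)$ at~$F$, and modify $C$ in the same way.
Then $\Phi(w,w')=\id$ for all pairs.

(Phases)
Throughout, we represent each finite circuit attached to a face by a homogeneous unitary, chosen as a function of the same local data.
Since $\Phi=\id$, we have
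\[
 C(w+\delta y)=\theta(w,y)\,V(y)\,C(w),
\]
with $\theta$ in $G=U(1)$ in the bosonic setting and in $G=U(1)/\{\pm1\}$ in the fermionic setting.
It depends only on $w$ and~$\delta y$, and $\theta(w,y+y')=\theta(w,y)\theta(w+\delta y,y')$.

Suppose that $y$ is supported on one face.
In $C(w+\delta y)^{-1}V(y)C(w)$, the factors outside a bounded neighborhood of that face cancel round by round.
So $\theta(w,y)$ depends only on~$y$ and on~$w$ near that face.
For general~$y$, order the faces once and for all and add the terms of~$y$ one at a time.
This writes $\theta$ as a local functional, for large enough~$R$.
By \ref{prop:local}(2), $\theta(pw,py)=\kappa(w+\delta y)/\kappa(w)$ for a local functional~$\kappa$.
Then $\kappa(w)^{-1}C(pw)$ is a circuit rule, with the local factors of~$\kappa$ as scalar gates.
It satisfies~\eqref{eq:split} for~$V^p$.
\end{proof}

\section{A symmetry detected by a twisted trace}

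In this section all sites are qudits of dimension~$p$.
We put
\begin{equation}\label{eq:parameters}
 h=2(p-1),\qquad k=(p-1)p^{e-1},\qquad d=2k-1,\qquad N=2d+5,\qquad m=N-h+1,
\end{equation}
and $\omega=\exp(2\pi i/p)$, $\zeta=\exp(2\pi i/q)$.
Let $P^1$ be the first Steenrod power, which has degree~$h$; for $p=2$ it means $Sq^2$.

\subsection{Flux operators}

Let $M$ be a finite union of $N$-simplices of~$\calT$, and let $\partial M$ be its frontier in~$\RR^N$.
Let $\tM\to M$ be a cyclic cover with $q$ sheets or with one sheet, and let $g$ generate its deck group.
The cover inherits the ordering of vertices and a relative fundamental cycle~$[\tM]$, both invariant under~$g$.
Write $C_0^i(\tM)$ for the $\FF_p$-valued cochains that vanish over~$\partial M$.
We put a qudit on each $m$-simplex that does not lie over~$\partial M$.
The Hilbert space then has a basis $|x\rangle$ with $x\in C_0^m(\tM)$, and $g|x\rangle=|gx\rangle$.

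Fix a cocycle on the simplicial $K(\FF_p,m+1)$ that represents $P^1$ of the fundamental class.
It turns an $(m+1)$-cocycle~$c$ on any simplicial set into an $(N+2)$-cocycle $\Theta(c)$.
This operation is natural in the simplicial set, and $\Theta(0)=0$.

Let $\chi_i$ and $\chi_{ij}$ be the indicator cochains of the vertex~$i$ and the edge~$ij$ of a standard simplex.
For $a\in C_0^{m-1}(\tM)$ and $x\in C_0^m(\tM)$, define a cocycle on $\Delta^2\times\tM$ and an element of~$\FF_p$ by
\[
 c(a,x)=\delta(\chi_2\times x-\chi_{02}\times a),\qquad
 \varphi(a,x)=\big\langle\Theta(c(a,x)),\,\Delta^2\times[\tM]\big\rangle .
\]
Cross products are Alexander--Whitney products for cochains and shuffle products for chains.
Let $E(x)=\delta(\chi_1\times x)$ on $\Delta^1\times\tM$.
The restrictions of $c(a,x)$ to the edges $01$, $12$, and $02$ are $0$, $E(x)$, and $E(x+\delta a)$.
The \emph{flux operators} are
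\[
 B(a)|x\rangle=\omega^{\varphi(a,x)}\,|x+\delta a\rangle .
\]

Over an $N$-simplex on which $a$ vanishes, $c(a,x)$ is pulled back from the product of that simplex with~$\Delta^1$.
This product has dimension $N+1$, so it does not contribute to~$\varphi$.
Hence $B(a)$ is supported near the support of~$a$ and is given by a local formula.
In particular, it is defined on all of~$\RR^N$ for finitely supported~$a$.

\begin{lemma}\label{lem:hom}
$B(a)B(a')=B(a+a')$.
\end{lemma}

\begin{proof}
On $\Delta^3\times\tM$ consider the cocycle $\delta\big(\chi_3\times x-\chi_{13}\times a'-\chi_{03}\times(a+a')\big)$.
On the faces $123$, $023$, and $012$ it restricts to $c(a',x)$, $c(a+a',x)$, and~$0$.
On the face $013$ we have $\chi_{03}+\chi_{13}=\delta\chi_3$ and $-\delta(\delta\chi_3\times a')=\delta(\chi_3\times\delta a')$, so the restriction is $c(a,x+\delta a')$.
The cocycle vanishes over~$\partial M$.
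Apply $\Theta$ and evaluate on the boundary of $\Delta^3\times[\tM]$ to get
\[
 \varphi(a',x)-\varphi(a+a',x)+\varphi(a,x+\delta a')=0 .\qedhere
\]
\end{proof}

Let the deck group act on a disc by rotations through multiples of $2\pi$ divided by its order.
Let $u\in H^2(M;\ZZ)$ be the Euler class of the associated disc bundle over~$M$.
Let $\bar a\in C_0^{m-1}(M)$ be the sum of~$a$ over the sheets.

\begin{lemma}\label{lem:phase}
If $x+\delta a=gx$, then $\bar a$ is a cocycle and
\[
 \varphi(a,x)=\varepsilon\,\langle u^{p-1}\cup\bar a,[M]\rangle,
\]
where the sign $\varepsilon$ does not depend on $a$ or~$x$.
\end{lemma}

\begin{proof}
The sum of $gx-x$ over the sheets is zero, so $\delta\bar a=0$.
Glue $12\times\tM$ to $02\times\tM$ by~$g$.
Regard $\Delta^2$ as a sector of a disc, with center at the vertex~$2$.
The quotient~$\Sigma$ of $\Delta^2\times\tM$ is then the disc bundle above, and its circle bundle is the image of $01\times\tM$.
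Let $\Sigma_0$ be the union of the circle bundle and the part of~$\Sigma$ over~$\partial M$.
Because $x+\delta a=gx$, the cocycle $c(a,x)$ descends to a relative cocycle~$c$ on $(\Sigma,\Sigma_0)$.

The Thom isomorphism in homology sends a simplex~$\sigma$ of~$M$ to $\sum_{\tilde\sigma}\Delta^2\times\tilde\sigma$, summed over the lifts of~$\sigma$.
If $\sigma$ has dimension $m-1$, only the term $-\delta\chi_{02}\times a$ of~$c$ contributes to the value of~$c$ on this chain.
That value is $\pm\bar a(\sigma)$, with a fixed sign.
So $[c]=\pm U\cup[\bar a]$, where $U$ is the Thom class.
Since $P^1U=U\cup u^{p-1}$, the Cartan formula gives
\[
 \varphi(a,x)=\pm\big\langle u^{p-1}\cup\bar a+P^1\bar a,\,[M]\big\rangle .
\]
(For $p=2$ we also use $Sq^1U=0$.)
Extend $\bar a$ by zero to a compactly supported cocycle on~$\RR^N$.
Its degree is less than~$N$, so its class vanishes, and therefore $\langle P^1\bar a,[M]\rangle=0$.
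\end{proof}

Taking the one-sheeted cover of a large box, we see that on~$\RR^N$
\begin{equation}\label{eq:closed}
 B(a)=1\quad\text{whenever }\delta a=0 .
\end{equation}

\subsection{The symmetry}

Cap product with the fundamental class of~$\RR^N$ is a chain homotopy equivalence from finitely supported cochains of~$\calT$ to finite chains.
By the method of acyclic carriers, a homotopy inverse~$D$ and the homotopies can be chosen to move supports by a bounded distance.
With coefficients in~$\FF_p$ we thus have $\delta D=\pm D\partial$.
Moreover, for an $h$-cycle~$\gamma$ and an $h$-cocycle~$v$ defined on a neighborhood of~$\gamma$ of fixed size,
\begin{equation}\label{eq:duality}
 \langle v\cup D\gamma,[\RR^N]\rangle=\pm\langle v,\gamma\rangle,
\end{equation}
with a fixed sign.

For an $h$-simplex~$\tau$, define an $\FF_p$-valued observable $b(\tau)$ by $B(D\tau)=\omega^{b(\tau)}$.
These observables are local, and they commute by~\ref{lem:hom}.
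By~\eqref{eq:closed}, every joint eigenvalue~$b$ is an $h$-cocycle.

For every $s\ge1$ there is a cohomology operation $H^{2i}(-;\ZZ/p^s)\to H^{2ip}(-;\ZZ/p^{s+1})$, the Pontryagin $p$-th power, that sends the reduction of an integral class~$v$ to the reduction of~$v^p$~\cite{Thomas}.
Compose $e-1$ of these operations, starting in degree~$h$ with coefficients in~$\FF_p$.
Represent the composite by a cocycle on the simplicial $K(\FF_p,h)$.
This gives a natural operation $b\mapsto f(b)$ from $\FF_p$-valued $h$-cocycles to $A$-valued $2k$-cocycles, with
\begin{equation}\label{eq:power}
 [f(b)]=v^{p^{e-1}}\bmod q\qquad\text{if }[b]=v\bmod p\text{ for an integral class }v .
\end{equation}

\begin{definition}\label{def:V}
For a $(d+1)$-simplex~$\sigma$, put $V_\sigma=\zeta^{f(b)(\sigma)}$.
\end{definition}

The operator $V_\sigma$ is a function of the observables $b(\tau)$ on the faces of~$\sigma$.
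Since $f(b)$ is a cocycle, $V$ is a $d$-dimensional symmetry.
The same formulas define $b$ and~$V$ on~$\tM$, away from the boundary.

\begin{proposition}\label{prop:trace}
Let $\tM$ have $q$ sheets, and let $M_0\subset M$ be a subcomplex whose distance from~$\partial M$ exceeds a suitable constant.
Let $y$ be an $A$-valued $(d+1)$-chain of~$\tM$ that lies over~$M_0$ and whose projection~$\bar y$ is a cycle.
Then $\Tr g^{-1}>0$ and
\[
 \Tr\big(g^{-1}V(y)\big)=\zeta^{\pm\langle u^k,\bar y\rangle}\,\Tr g^{-1},
\]
with a sign that does not depend on~$y$.
\end{proposition}

\begin{proof}
The trace of $g^{-1}B(a)$ is the sum of $\omega^{\varphi(a,x)}$ over the solutions~$x$ of $gx-x=\delta a$.
The deck group acts freely on simplices, so solutions exist exactly when $\delta\bar a=0$.
Their number is then the number of invariant cochains, which is $\Tr g^{-1}$.
By~\ref{lem:phase},
\begin{equation}\label{eq:fourier}
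 \frac{\Tr(g^{-1}B(a))}{\Tr g^{-1}}=
 \begin{cases}
  \omega^{\varepsilon\langle u^{p-1}\cup\bar a,[M]\rangle}&\text{if }\delta\bar a=0,\\
  0&\text{otherwise.}
 \end{cases}
\end{equation}

Write $B(a)=\sum_\beta\omega^{\beta(a)}\Pi_\beta$, where $\beta$ runs over the linear functionals on $C_0^{m-1}(\tM)$ and the $\Pi_\beta$ are the joint spectral projections.
The right side of~\eqref{eq:fourier} is a character of a subgroup, extended by zero.
By Fourier inversion, $\mu(\beta)=\Tr(g^{-1}\Pi_\beta)/\Tr g^{-1}$ is the uniform probability distribution on those~$\beta$ for which
\[
 \beta(a)=\varepsilon\langle u^{p-1}\cup\bar a,[M]\rangle\quad\text{whenever }\delta\bar a=0 .
\]

Fix such a~$\beta$.
It vanishes when $\bar a=0$, so $\beta(a)=\bar\beta(\bar a)$ for a functional~$\bar\beta$.
Over~$M_0$, the corresponding eigenvalue~$b$ is therefore the pullback of the cochain $\bar b(\tau)=\bar\beta(D\tau)$.
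By~\eqref{eq:duality}, $\bar b$ takes the value $\pm\langle u^{p-1},\gamma\rangle$ on every $h$-cycle~$\gamma$ of~$M_0$.
So $\bar b$ is a cocycle in the class $\pm u^{p-1}\bmod p$.
By naturality and~\eqref{eq:power},
\[
 \langle f(b),y\rangle=\langle f(\bar b),\bar y\rangle=\pm\langle u^k,\bar y\rangle\pmod q .
\]
Thus $V(y)$ is the same scalar on every $\Pi_\beta$ with $\mu(\beta)\neq0$, and the formula follows.
\end{proof}

\section{Nontrivial QCAs in high dimensions}

\begin{theorem}\label{thm:main}
Let $p$ be a prime, odd in the fermionic setting.
Let $e\ge2$ and $d=2(p-1)p^{e-1}-1$.
For $1\le j\le d$, let $n_j$ be the exponent of the group $\Hst^{d-j}(\ZZ/p^e;Q_j)$.
Then $p^{e-1}$ divides $n_1n_2\cdots n_d$.
\end{theorem}

\begin{proof}
Use the parameters~\eqref{eq:parameters} and the symmetry~$V$ of~\ref{def:V}.
In the fermionic setting we regard its qudits as trivially graded.
By~\ref{thm:split}, $V^n$ splits for $n=p\,n_1\cdots n_d$.
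Fix $L$, the ancillas, and a circuit rule~$C$ that splits it.
We must show that $q$ divides~$n$.

(The test space)
The lens space $\Lambda=S^{2k+1}/(\ZZ/q)$ has dimension $d+2$, so it embeds smoothly in~$\RR^N$.
Choose a tubular neighborhood, and dilate until its radius is much larger than all the lengths involved in $V$ and~$C$.
Let $M$ be the union of the coarse $N$-cubes contained in the neighborhood, and let $M_0$ be the union of those that meet~$\Lambda$.
The retraction onto~$\Lambda$ pulls the cover $S^{2k+1}\to\Lambda$ back to a cover $\tM\to M$.
On~$\Lambda$, the class~$u^k$ generates $H^{2k}(\Lambda;\ZZ)=\ZZ/q$.
Hence $M_0$ carries a coarse $A$-valued $2k$-cycle~$\bar y$ with $\langle u^k,\bar y\rangle=1$.

Lift $\bar y$ to a coarse chain~$y$ of~$\tM$.
The boundary $\partial y$ projects to zero and the deck group acts freely.
So there is a coarse $d$-chain~$w$ over~$M_0$ with
\[
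 \partial y=gw-w .
\]

(Lifting the rule)
To the qudits on~$\tM$ add the lifts of the ancillas that lie in~$M$.
The local formulas for the factors of~$C$ define $C(w')$ on~$\tM$ for every coarse chain~$w'$ over~$M_0$.
They are the same on all sheets, so $C(gw')=g\,C(w')\,g^{-1}$.

Equation~\eqref{eq:split} for~$V^n$ remains true on~$\tM$, for chains over~$M_0$.
It suffices to check it when the $(d+1)$-chain is supported on a single face.
In that case all factors outside a bounded ball cancel.
The ball lifts isometrically, and what remains is an instance of~\eqref{eq:split} in~$\RR^N$.
Therefore $g\,C(w)\,g^{-1}=V(y)^n\,C(w)$, that is,
\begin{equation}\label{eq:conjugate}
 g^{-1}\,V(y)^n=C(w)\,g^{-1}\,C(w)^{-1},
\end{equation}
up to sign in the fermionic setting.

(Traces)
The Hilbert space on~$\tM$ is finite dimensional, so we can take the trace of~\eqref{eq:conjugate}.
On each orbit of $q$ ancilla sites, $g^{-1}$ is a cyclic permutation of $q$ copies of one Hilbert space.
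Its trace is the dimension of that space.
This is also true in the fermionic setting, because a cycle of odd length is an even permutation and introduces no sign.
The ancillas thus contribute the same positive factor to both sides.
By~\ref{prop:trace} applied to~$ny$, we get $\zeta^n=1$ in the bosonic setting.
In the fermionic setting we get $\zeta^n=\pm1$, and $q$ is odd.
In both cases $q$ divides~$n$.
\end{proof}

The next three corollaries hold in both settings.

\begin{corollary}\label{cor:prime}
For every odd prime~$p$ there is a dimension~$j$ with
\[
 2p-5\le j\le 2p(p-1)-1,\qquad j\equiv-1,\,-2,\text{ or }-3\pmod{2p-2},
\]
such that $Q_j$ has an element of order~$p$ or is not $p$-divisible.
In particular, $Q_j\neq0$.
\end{corollary}

\begin{proof}
Take $e=2$, so that $d=2p(p-1)-1\equiv-1\pmod{2p-2}$.
By~\ref{thm:main}, $\Hst^{d-j}(\ZZ/p^2;Q_j)\neq0$ for some $1\le j\le d$.
Since $d-j<2p^2-2$, \ref{lem:cartan} shows that $d-j\equiv0,1,2\pmod{2p-2}$ and that multiplication by~$p$ on~$Q_j$ is not bijective.
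The least positive integer in the three residue classes is $2p-5$.
\end{proof}

\begin{corollary}\label{cor:density}
There are infinitely many dimensions~$j$ in which some periodic QCA on~$\ZZ^j$ is not stably a composition of circuits and shifts.
The number of such $j\le X$ is at least $X^{1/2-o(1)}$.
\end{corollary}

\begin{proof}
By~\ref{cor:prime}, each prime $5\le p\le\sqrt{X/2}$ gives a dimension $5\le j\le X$ with $Q_j\neq0$.
There are $X^{1/2-o(1)}$ such primes.
A given~$j$ can arise from~$p$ only if $2p-2$ divides $j+1$, $j+2$, or $j+3$.
By the divisor bound, it arises from at most $X^{o(1)}$ primes.
\end{proof}

\begin{corollary}\label{cor:every}
For every odd prime~$p$, there are infinitely many~$j$ such that $Q_j$ has an element of order~$p$ or is not $p$-divisible.
In the bosonic setting the same holds for $p=2$.
\end{corollary}

\begin{proof}
Suppose that there are only $s$ such dimensions.
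Choose $e\ge s+2$ so large that they are all at most $d-2$.
By~\ref{lem:cartan}, $n_j$ divides~$p$ for these~$j$, and $n_j=1$ for all others.
Then $n_1\cdots n_d$ divides~$p^s$, contrary to~\ref{thm:main}.
\end{proof}

\begin{remark}
The smallest case, $p=e=2$ and $d=3$, gives another proof of the known fact that the bosonic group~$Q_3$ is nonzero~\cite{Yang,KLH2}.
Indeed, $n_2=1$ because $Q_2=0$.
Also $n_1=1$, because $Q_1=\mathbb Q_{>0}$ is torsion-free and so $\Hst^2(\ZZ/4;Q_1)=0$.
Hence $Q_3$ has an element of order two.
\end{remark}

\begin{remark}
The operator of the symmetry~$V$ on a coordinate $d$-plane is a QCA in dimension $d=2(p-1)p^{e-1}-1$.
We expect it to be nontrivial, but \ref{thm:main} does not prove this, since the obstruction could be carried by lower-dimensional faces instead.
It also remains open whether $Q_j\neq0$ for all large~$j$, and whether the classes found here survive when circuits are replaced by Hamiltonian evolutions with tails.
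\end{remark}

\end{document}
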